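# A group of intermediate growth on which every positive harmonic function is constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely generated group of intermediate growth on which, for every finitely supported symmetric generating measure, all positive harmonic functions are constant. Thus the strong Liouville property does not characterize virtually nilpotent groups. This answers a question of Tointon in the negative.

## 1. Introduction

Let $\mu$ be a finitely supported symmetric probability measure whose support generates a group $G$. A function $u$ is *harmonic* if $u(g)=\sum_s\mu(s)u(gs)$. The pair $(G,\mu)$ is *strong Liouville* if every positive harmonic function is constant.

Margulis [Ma] proved this property for nilpotent groups, and Hebisch and Saloff-Coste [HS] for all groups of polynomial growth. Non-constant positive harmonic functions were found by Bougerol and Élie [BE] on a class of groups of exponential growth related to Lie groups. Amir and Kozma [AK] found them on every group of exponential growth; see [Po, MST] for extensions.

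This leaves intermediate growth. Tointon [To, Question 8.5] asked whether every group that is not virtually nilpotent carries a non-constant positive harmonic function; see also Perl and Yadin [PY, Question 12]. For bounded harmonic functions and arbitrary measures, the analogous characterization of virtually nilpotent groups is a theorem [FHTV]. We show that for positive harmonic functions and finitely supported symmetric measures it fails.

**Theorem.** *There is a finitely generated group $G$ of intermediate growth such that $(G,\mu)$ is strong Liouville for every finitely supported symmetric generating measure $\mu$. Given any function $f$ with $f(n)^{1/n}\to1$, one can choose $G$ so that its ball of radius $n$ has at least $f(n)$ elements for infinitely many $n$.*

In particular, the Martin boundary of every Cayley graph of $G$ is a point, and "exponential" cannot be replaced by "superpolynomial" in [AK]. We do not decide the case of the first Grigorchuk group, which is asked about in [AK].

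**Outline.** Section 2 gives a wreath product construction, the *screen*, which makes all positive harmonic functions almost constant along edges. It uses very large finite generating subgroups. Section 3 generates these subgroups from a fixed generating set. Sections 4 and 5 show that this increases the gradient by only a bounded factor. Sections 6 and 7 show that the functions induced on a single screen are almost harmonic. Section 8 combines these facts.

The wreath recursions and the limit construction follow Grigorchuk [Gr], Segal [Se] and Brieussel [Br]. The even-parity constraint in Lemma 2 is modelled on Grigorchuk's relation $bcd=1$. Following a random walk through a wreath recursion goes back to Bartholdi and Virág [BV]. The use of commuting operators on minimal harmonic functions goes back to Choquet and Deny [CD].

**Conventions.** Groups act on the right. A finitely supported measure $\sigma$ acts on functions by $\sigma\varphi(g)=\sum_s\sigma(s)\varphi(gs)$. The uniform measure on a finite group $D$ is $P_D$.

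A *marked group* $(G;A,B)$ is a group generated by two finite subgroups. Its *letters* are the elements of $A\cup B$, and $|g|$ is the word length. For positive $\varphi$ put
$$\operatorname{Lip}\varphi=\sup\{|\log(\varphi(gs)/\varphi(g))|:\ g\in G,\ s\in A\cup B\}.$$
In a wreath product $G'\wr\operatorname{Sym}(X)$, the copy of $h\in G'$ at $x$ is $h^{(x)}$. The *sections* $g_x$ of $g$ are defined by $g=(\prod_x g_x^{(x)})\pi$, with $\pi$ a permutation.

We use two standard facts.

* By Krein–Milman, a homogeneous linear inequality holds for all positive harmonic functions if it holds for the *minimal* ones. These are the $u$ such that every harmonic $v$ with $0\le v\le Cu$ is a multiple of $u$.
* By Kesten's theorem [Ke], a finitely supported symmetric probability measure $\sigma$ on an amenable group, with $\sigma(1)>0$, satisfies $\sigma^n(1)^{1/n}\to1$.

Throughout, $F=\mathrm{SL}_2(\mathbb F_5)$. It is perfect, has order $120$, and has centre $\{\pm I\}$.

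## 2. Contracting harmonic ratios

A *harmonic pair* on $(G;A,B)$ consists of positive functions with $u_A=P_Au_B$ and $u_B=P_Bu_A$. Let $r_-(G)$ and $r_+(G)$ be the infimum and supremum of $u_B(1)/u_A(1)$ over all such pairs. Then $|B|^{-1}\le r_-\le1\le r_+\le|A|$. Put $\rho(G)=r_+/r_-$. Translation invariance gives
$$\operatorname{Lip}u_A,\ \operatorname{Lip}u_B\le\log\rho(G).\tag{2.1}$$

Let $(G';A',B')$ be amenable and $X$ finite. In $G'\wr\operatorname{Sym}(X)$ consider
$$A=\Big(\prod_xD^A_x\Big)\rtimes M_A,\qquad B=\Big(\prod_xD_x^B\Big)\rtimes M_B.$$
Here each $D^A_x,D_x^B$ is $1$, $A'$ or $B'$, both $A'$ and $B'$ occur, and $Q=\langle M_A,M_B\rangle$ is transitive. Then $G=\langle A,B\rangle=G'\wr Q$.

Place a particle on each point of $X$ and alternate $A$-steps and $B$-steps. In a $D$-step, the particle at $x$ is *hit* by the factor of $D$ at $x$, if that factor is nontrivial. A uniform element of $M_D$ then moves the particles. Let $\omega_y\in\{A',B'\}$ be the first group to hit particle $y$. When the first step is a $D$-step, put
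$$Z_D(z)=\mathbb E\prod_{y:\ \omega_y=B'}z_y .$$

**Lemma 1.** *If $[r_-(G'),r_+(G')]\subset[l,h]$ with $0<l<h$, then $r_\pm(G)$ lie between the minimum and maximum of $Z_B/Z_A$ on $\{l,h\}^X$. In particular $\rho(G)\le\rho(G')^{2|X|}$.*

*Proof.* We may take $u_A$ to be a minimal solution of $P_AP_Bu=u$. View functions on $G$ as functions of $((g_y),\pi)$. Given the random permutations, an alternating product of $P_A,P_B$ acts in coordinate $y$ by the product of the projections $P_{A'},P_{B'}$ that hit that particle.

The operator $T=1-(P_{A'}-P_{B'})^2$ commutes with both projections, and
$$TP_{A'}=P_{A'}P_{B'}P_{A'},\qquad TP_{B'}=P_{B'}P_{A'}P_{B'}.$$
Its action $T_y$ in coordinate $y$ therefore commutes with $P_A$ and $P_B$.

Expand $u_A=(P_AP_B)^nu_A$ over the permutations. By transitivity and (2.1), the terms in which $y$ is never hit total at most $C(1-c)^nu_A$. The operator $T_y$ takes each remaining term to a nonnegative function. Hence $0\le T_yu_A\le Cu_A$, and minimality gives $T_yu_A=\lambda_yu_A$.

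Kesten's theorem, applied to $P_{A'}P_{B'}P_{A'}$, gives $\lambda_y\ge1$. If the hits on $y$ alternate $k_y$ times, the expansion gives $u_A(1)\ge c\,\mathbb E\prod_y\lambda_y^{k_y/2}$, with $c$ independent of $n$. All $k_y$ tend to infinity, so all $\lambda_y$ equal $1$.

Consequently each term of the expansion depends only on the first hits $\omega$, the last hits $\omega'$, and the final permutation $\pi$. The walk on $Q$ mixes, so $(\omega',\pi)$ is asymptotically independent of $\omega$. If the last step is a $B$-step, its limit law does not depend on the type of the first step. Thus, for $D=A,B$,
$$u_D(1)=\mathbb E_D\Psi(\omega),\qquad \Psi(\omega)=\Big(\bigotimes_yP_{\omega_y}\Big)v(1),$$
where $v=\mathbb E\,(\bigotimes_yP_{\omega'_y})u_A(\cdot,\pi)$ under the limit law.

In each coordinate, $(P_{A'}v,P_{B'}v)$ is a harmonic pair. Apply $L_+=hP_{A'}-P_{B'}$ or $L_-=P_{B'}-lP_{A'}$ in one coordinate and evaluate that coordinate at $1$. The result is nonnegative and satisfies the same equations in the other coordinates. So every tensor product of the $L_\pm$ is nonnegative on $v$. Since
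$$(h-l)P_{A'}=L_++L_-,\qquad (h-l)P_{B'}=lL_++hL_-,$$
$\Psi$ is a nonnegative combination of the functions $\prod_{\omega_y=B'}z_y$ with $z\in\{l,h\}^X$. ∎

We use two instances of this construction.

* *Binary:* $X=\{1,2\}$, $A=\operatorname{Sym}(X)$, $B=A'^{(1)}\times B'^{(2)}$.
* *Six-point:* $X=\{1,\dots,6\}$, $A=\{1,(12)(34),(34)(56),(12)(56)\}$, and $B=\langle(23),(45)\rangle\times A'^{(1)}\times B'^{(6)}$.

**Lemma 2.** *Start with an amenable marked group and repeatedly apply the binary construction followed by the six-point construction. Then $\rho$ tends to $1$.*

*Proof.* It suffices to show that one repetition replaces any bound $\rho>1$ by a bound $\Phi(\rho)<\rho$, with $\Phi$ continuous. Put $t=(\rho-1)/(\rho+1)$. In the binary construction $Z_B/Z_A=2z_2/(z_1+z_2)$, so its ratios lie in $[1-t,1+t]$.

In the six-point construction, conditioning on the first step gives
$$Z_A(z)=\operatorname*{avg}_{a\in A}Z_B(z\circ a),\qquad Z_B(z)=z_6\operatorname*{avg}_{b\in\langle(23),(45)\rangle}Z_A((1,z_2,z_3,z_4,z_5,1)\circ b).$$
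These are the stationarity equations of a chain on $\{0,1\}^6$ that forgets its initial state. They therefore have a unique normalized multi-affine solution. Substitution shows that it is $Z_B=z_6W/75$, where, with $\tau_i=z_i-1$,
$$\begin{aligned}W=W(z_2,z_3;z_4,z_5)={}&75+25(\tau_2+\tau_3)+50(\tau_4+\tau_5)+5\tau_2\tau_3+30\tau_4\tau_5\\&+15(\tau_2+\tau_3)(\tau_4+\tau_5)+3\tau_2\tau_3(\tau_4+\tau_5)\\&+7(\tau_2+\tau_3)\tau_4\tau_5+\tau_2\tau_3\tau_4\tau_5 .\end{aligned}$$
Thus $Z_B/Z_A=4z_6W/N$, where
$$N=z_6[W+W(z_1,z_4;z_3,z_5)]+z_5[W(z_2,z_4;z_3,z_6)+W(z_1,z_3;z_4,z_6)].$$
As $W$ has nonnegative coefficients in $z$, this ratio decreases in $z_1$ and increases in $z_6$.

For signs $\sigma=(\sigma_2,\dots,\sigma_5)$ and $-1<t<1$, let $E_\sigma(t)$ be the value of $N/W$ at $z_1=1-t$, $z_6=1+t$, $z_i=1+\sigma_it$. By Lemma 1 we may take
$$\Phi(\rho)=\rho\,\frac{\max_\sigma E_\sigma(-t)}{\min_\sigma E_\sigma(t)}.$$

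To evaluate $E_\sigma$, index each pair of arguments of $W$ by $+$, $-$ or $0$, according as its signs are both plus, both minus, or mixed. Then
$$\begin{gathered}W_{00}=75-35t^2+t^4,\qquad W_{0+}=75+100t+25t^2-6t^3-t^4,\\ W_{+0}=75+50t-25t^2-14t^3-t^4,\qquad W_{-+}=75+50t-25t^2-8t^3+t^4,\\ W_{++}=75+150t+95t^2+20t^3+t^4.\end{gathered}$$
The other values follow by $t\mapsto-t$. For $\sigma=(+,-,+,-)$ we obtain
$$E_*(t)=4-\frac{24t^2(5-t-t^2)}{75-35t^2+t^4}.$$
For the other fifteen sign patterns,
$$5N-(20+t-9t^2)W=2t\sum_{j=0}^5Q_j\Big(\frac{1+t}2\Big)^{5-j}\Big(\frac{1-t}2\Big)^j,$$
with the following nonnegative coefficients.

| $\sigma$ | $Q_0$ | $Q_1$ | $Q_2$ | $Q_3$ | $Q_4$ | $Q_5$ |
|---|---|---|---|---|---|---|
| ++++ | 3294 | 6129 | 4024 | 1194 | 154 | 5 |
| +++− | 120 | 2003 | 2856 | 1434 | 352 | 35 |
| ++−+ | 1550 | 6833 | 8796 | 4574 | 982 | 65 |
| ++−− | 56 | 1775 | 5484 | 5318 | 1932 | 235 |
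| +−++ | 902 | 2549 | 2136 | 898 | 290 | 25 |
| +−−+ | 294 | 2589 | 5564 | 4534 | 1614 | 205 |
| +−−− | 0 | 243 | 1756 | 2894 | 1572 | 335 |
| −+++ | 2702 | 8189 | 8096 | 3258 | 530 | 25 |
| −++− | 164 | 2499 | 5864 | 4674 | 1444 | 155 |
| −+−+ | 1094 | 6549 | 12004 | 8574 | 2374 | 205 |
| −+−− | 60 | 1463 | 6396 | 9294 | 4872 | 715 |
| −−++ | 782 | 4033 | 5984 | 3250 | 706 | 45 |
| −−+− | 12 | 679 | 2536 | 2618 | 780 | 175 |
| −−−+ | 182 | 2529 | 7796 | 8518 | 3350 | 425 |
| −−−− | 4 | 259 | 2524 | 6214 | 4944 | 855 |

Put $q(t)=4+t/5-9t^2/5$. For $0<t<1$ these fifteen patterns satisfy $E_\sigma(t)\ge q(t)>q(-t)\ge E_\sigma(-t)$. Moreover,
$$E_*(t)>E_*(-t),\qquad E_*(t)>4-2t^2>q(-t),\qquad q(t)>4-\tfrac85t^2>E_*(-t).$$
Hence $\Phi(\rho)<\rho$. ∎

We next replace the generating subgroups by groups generated by copies of $F$. Let $Y=Y_A\cup Y_B$ be the union of two regular $F$-sets with one common point $o$. In $G'\wr\operatorname{Sym}(Y)$ put $A^*=A'\wr_{Y_A}F$ and $B^*=B'\wr_{Y_B}F$. Let $\hat A$ and $\hat B$ be the normal closures of $F$ in these two groups, and let $\hat G=\langle\hat A,\hat B\rangle$.

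**Lemma 3.** *If $G'$ is amenable, then $\rho(\hat G)\le\rho(G')^{478}$.*

*Proof.* We may assume that the abelianization maps extend to a homomorphism $\chi:G'\to A'^{\rm ab}\times B'^{\rm ab}$. Indeed, we can replace $G'$ by the subgroup of $G'\times A'^{\rm ab}\times B'^{\rm ab}$ generated by the graphs of these maps. This is a finite central extension. A central element multiplies a minimal harmonic function by a positive constant, which is $1$ if the element has finite order. So $\rho(G')$ is unchanged, while the old $\hat G$ is a quotient of the new one.

Extend $\chi$ to $G^*=\langle A^*,B^*\rangle$ by multiplying over the coordinates. Then $\hat A=A^*\cap\ker\chi$ and $\hat B=B^*\cap\ker\chi$. Put
$$C_A=A'^{\,Y_A\setminus o},\qquad C_B=B'^{\,Y_B\setminus o},\qquad C=C_A\times C_B.$$
The group $C$ normalizes $\hat A$ and $\hat B$. Also $A^*C=\hat AC$ and $B^*C=\hat BC$, so $G^*=\hat GC$. Finally,
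$$\hat G\cap C\subset C\cap\ker\chi=(C_A\cap\hat A)\times(C_B\cap\hat B).$$
Since $C_A$ commutes with $\hat B$ and $C_B$ with $\hat A$, both members of a harmonic pair on $\hat G$ are right invariant under this last group. They therefore extend to $G^*$ by $u(gc)=u(g)$, and the extensions form a harmonic pair for $A^*,B^*$. Apply Lemma 1 with $|Y|=239$. ∎

## 3. The groups

### Blocks and towers

A *block* from a pair of finite groups $(A,B)$ to a pair $(A',B')$ consists of:

* a finite set $X$ and subgroups $A,M\le\operatorname{Sym}(X)$ generating a transitive group $Q$;
* groups $D_x$, each a subgroup of $A'$ or of $B'$, constant on $M$-orbits and together generating $A'*B'$;
* an identification $B=(\prod_xD_x)\rtimes M$.

A point with $1\ne D_x\le A'$ is an *$A$-gate*, and *$B$-gates* are defined likewise. A block gives a surjection $A*B\to(A'*B')\wr Q$.

A *tower* is an infinite sequence of blocks, from $(A_k,B_k)$ to $(A_{k+1},B_{k+1})$. Let $G_k$ be the quotient of $A_k*B_k$ by the union of the kernels of the iterated maps. The groups $A_k,B_k$ embed in $G_k$, and $G_k=G_{k+1}\wr Q_k$. The group of the tower is $G=G_0$. Each of its relations follows from finitely many blocks. We write $V_k=X_0\times\dots\times X_{k-1}$ for the vertices of level $k$.

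Fix a sufficiently large absolute constant $m$, divisible by $3$, and put $\Pi=(F,F^{m+2})$. We use three ingredients.

**Corridors.** Take copies $Y_1,\dots,Y_{2R+1}$ of $F$, and identify $-I\in Y_j$ with $I\in Y_{j+1}$. Let $A=F$ act simultaneously on the odd cells and $M=F$ on the even cells. Put $D_\alpha=F$ at $\alpha=I\in Y_1$, and $D_\beta=F^m$ at $\beta=-I\in Y_{2R+1}$. This is a block from $\Pi$ to $(F,F^m)$.

**Phases.** Let $E_i=\langle D_i,D_i'\rangle$, $1\le i\le N$, be finite groups, with some $D_i'\ne1$. Put $E=\prod E_i$. A *phase of length $J\ge2$* consists of $J$ blocks leading from $(F,F^J\times\prod(D_i\times D_i'))$ to $(F,E)$. After $j\ge1$ blocks the pair is $(F,F^{J-j}\times E)$.

In each of these blocks, $A=F$ acts regularly on $X=F$, the group $M$ is trivial, and $\alpha=I$ carries $D_\alpha=A'=F$. In the first block, $\beta=-I$ carries $F^{J-1}\times\prod D_i$, and a third point $\gamma$ carries $\prod D_i'$. In the other blocks, $\beta$ carries all of $B'$.

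**Screens.** Start from a group marked by $\Pi$. Perform $S\ge1$ repetitions of Lemma 2, then the construction of Lemma 3, and then the construction with $X=A=F$ and $B=A'^{(I)}\times B'^{(-I)}$. The groups in $\Pi$ are perfect, so $\hat B$ contains all their copies in $B^*$. The composite is therefore a single block from $(F,H)$ to $\Pi$, where $H=\hat A\times\hat B$ is generated by copies of $F$.

If $\Lambda_S$ is the group obtained by placing this block over a fixed amenable group, Lemmas 1–3 give
$$\rho(\Lambda_S)\to1\qquad(S\to\infty).\tag{3.1}$$

### Stages

The *stage* $\Sigma(R,S,p)$ leads from $\Pi$ to $\Pi$ in four parts.

1. It starts with the corridor with parameter $R$.

2. Then come $p$ phases, each replacing $F^{3J}$ by $F^{6J}$. For these, note that $F^6$ is generated by two copies of $F$: the diagonal, and the diagonal twisted by six distinct inner automorphisms. They generate modulo the centre because $F/\{\pm I\}$ is simple, and hence generate because $F^6$ is perfect.

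3. Then come $b$ phases that produce $H$, where $H$ is generated by $2^b$ copies of $F$ and $b\ge1$. Put $H_b=H$. Suppose $H_j$ is generated by $2^j$ powers of $F$. Divide these into two halves, generating $H_j'$ and $H_j''$, and put $H_{j-1}=H_j'\times H_j''$. This group is generated by $2^{j-1}$ powers of $F$, and $H_0=F^{2^b}$.

   Write $F^{2^pm}=F^{2^pm-2^b}\times H_0$, and divide $2^pm-2^b$ into $b$ nearly equal phase lengths. The $j$th phase replaces $H_{j-1}$ by $H_j$. It carries along each unused factor $F$ with $D_i=F$ and $D_i'=1$.

4. It ends with the screen with parameter $S$.

Call the stage *admissible* if its phases, numbered $r=1,2,\dots$, satisfy
$$J_r\ge m/3+r-1,\qquad J_{r+1}\le6J_r,\qquad C_E(J_r+N_r)\le e^{\sqrt{J_r}}.\tag{3.2}$$
Here $C_E$ is the constant of Lemma 6, which depends only on $\max|E_i|$ in that phase. Since $m$ is large, the stage is admissible whenever $p$ is large in terms of $S$. Fix an admissible stage $\Sigma_0$. Let $\Lambda_0$ be the group of the periodic tower $\Sigma_0,\Sigma_0,\dots$.

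### Growth

Let $\ell(g)$ be the least number of $B$-letters in a word for $g$. Across one stage,
$$\sum_x\ell(g_x)\le\tfrac23\ell(g)+C,\tag{3.3}$$
with $C$ depending on the stage. To see this, count the changes from $A'$-letters to $B'$-letters in the section words.

* In a construction with one $A$-gate there are at most $\ell(g)$ changes.
* The same bound holds in Lemma 3, since each change requires a particle to be at $o$ when a $\hat B$-letter is applied.
* In the six-point construction, each change requires a passage from $1$ to $6$, and so three rightward $A$-moves. An $A$-letter makes at most two rightward moves.

By (3.3), the logarithmic growth rate with respect to $\ell$ at the top of a stage is at most $2/3$ of the rate at its bottom. These rates are uniformly bounded, because the pair is always $\Pi$. Thus every tower of stages has subexponential growth, and all its groups are amenable. It has superpolynomial growth, since it contains direct products of arbitrarily many infinite finitely generated groups.

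For $\Lambda_0$, iterating (3.3) $j$ times bounds the logarithm of the size of the $n$-ball by $C((2/3)^jn+C^j)$. Optimizing in $j$ gives some $0<a<1$ such that
$$\log|\mathrm{Ball}_{\Lambda_0}(n)|\le Cn^a.\tag{3.4}$$

### Reduction to one stage

Let $\Gamma=F*F^{m+2}$. Let $\mathcal M_i$ be the compact set of symmetric probability measures on its $i$-ball that give mass at least $1/i$ to every letter, including the identity.

**Proposition 4.** *Fix $i$ and a finite sequence of stages, called the prefix. For every sufficiently large $R$ there is an admissible stage $\Sigma(R,S,p)$ with the following property. On the group of the tower*
$$\text{prefix},\ \Sigma(R,S,p),\ \Sigma_0,\ \Sigma_0,\dots,\tag{3.5}$$
*every positive harmonic function for every $\mu\in\mathcal M_i$ has $\operatorname{Lip}\le1/i$.*

*Proof of the Theorem.* The bound $2/i$ holds for every tower that agrees with (3.5) to a sufficiently large depth. Otherwise, pull counterexamples back to $\Gamma$, translate and normalize them, and pass to a limit of the functions and measures. Each relation of (3.5) follows from finitely many blocks. The limit therefore descends to the group of (3.5), contradicting the proposition.

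Take a sufficiently long initial part of (3.5) as the next prefix, and repeat with $i+1$. This defines a tower, whose group $G$ has intermediate growth. Given $\mu$ as in the Theorem, a power of $(\delta_1+\mu)/2$ lifts to an element of $\mathcal M_i$ for all large $i$. Hence every positive $\mu$-harmonic function has $\operatorname{Lip}=0$.

For the last assertion, let $w$ be the product of the central involutions of $A$ and $M$ in a corridor. The $w$-orbit of $\beta$ has $2R+2$ points. For $1\neq s\in D_\beta$, the $2^R$ products $s^{e_1}w\cdots s^{e_R}w$ with $e_j\in\{0,1\}$ are therefore distinct. Their copies in $G$ have length at most $CR$, with $C$ depending only on the prefix. At each step choose $R$ so large that $2^R\ge f(CR)$. ∎

From now on, $G$ is the group of (3.5). Let $k_0$ be the level at the bottom of the corridor of $\Sigma(R,S,p)$, and let $k_1=k_0+K$ be the level at the top of its screen. Then $\Lambda=G_{k_1}$ depends on $S$ but not on $p$.

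Replace $\mu$ by a fixed power, so that $\mu(s^{(v)})\ge c$ for every $v\in V_{k_0-1}$ and every letter $s$ of that level. The power and $c>0$ depend only on the prefix and $i$. All estimates below are uniform over $\mathcal M_i$.

## 4. Following one section

### Slices and moves

Let $f_0>0$ on $G$, put $f_j=\mu^jf_0$, and fix a horizon $n$. A *slice* of level $k\ge k_0$ is a function on $G_k$ of the form
$$h\mapsto f_j(gh^{(v)}),\qquad j\le n,\ g\in G,\ v\in V_k,$$
together with the data $(j,g,v)$. It is *terminal* if $j=0$. Let $\varepsilon_k$ be the supremum of $\operatorname{Lip}$ over the slices of level $k$.

Some nonterminal slices will have a *type* $D\in\{A,B\}$. For each of them we construct a finite expansion
$$\varphi=\sum_rp_r\,\nu_r\varphi_r.\tag{4.1}$$
The $p_r$ are probability weights. The *labels* $\nu_r$ are probability measures on $D$. Each $\varphi_r$ is a slice with a smaller time index, and is terminal or of the other type. Every untyped slice will be a convex combination of typed and terminal slices.

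A *move* from $(\varphi,h)$ goes to $(\varphi_r,hs)$ with probability $p_r\nu_r(s)\varphi_r(hs)/\varphi(h)$. This is the *tilted law*. When $f_0\equiv1$ we call it the untilted law.

**Level $k_0$.** The sections at level $k_0-1$ of elements of $\operatorname{supp}\mu$ have length at most some $r_0$, independent of $R$. Let the *$A$-zone* consist of the vertices of $V_{k_0}$ whose last coordinate lies in the first $r_0+2$ cells of the corridor. Define the *$B$-zone* using the last $r_0+2$ cells. For large $R$ and $y\in\operatorname{supp}\mu$, the section $y_v$ lies in $A_{k_0}$ on the $A$-zone, lies in $B_{k_0}$ on the $B$-zone, and is trivial elsewhere. The zone of $v$ determines the type.

Expand $f_j=\mu f_{j-1}$ repeatedly and follow the vertex, using
$$h^{(v)}y=\bar y\,(hy_v)^{(vy)}\qquad\text{where }y=y_v^{(v)}\bar y.$$
Split $\mu$ into point masses, except when the last coordinate of $v$ is $\beta$. There, first split off a fixed positive multiple of $P_{B_{k_0}}^{(v)}$. Stop at the other zone or at time $0$. The label is the convolution of the measures applied in the marked coordinate.

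**From level $k$ to level $k+1$.** A slice at $(v,x)$ has type $D$ if $v$ has type $B$ and $x$ is a $D$-gate. Apply (4.1) repeatedly at level $k$ and follow $x$. An $A$-move only moves this point. In a $B$-move write $b=b_x^{(x)}\bar b$, where $x$ is the current position. For the labels used below, $b_x$ and $\bar b$ are independent. We can therefore sum over $\bar b$ and record the law of $b_x$.

Stop at a terminal slice, or at a slice of type $B$ with the point at a gate of the other type. The new label is the convolution of the recorded laws. At every level, an untyped slice is treated by running the same procedure until it acquires a type or terminates.

It remains to ensure the independence just used. For a probability measure $\nu$ on $D$ put $d(\nu)=1-|D|\min\nu$. At the top of each phase, corridor or screen, split every label into $(1-d(\nu))P_D$ and multiples of point masses. Uniform measures and point masses have the required independence. Inside a phase, the labels are then product measures on the displayed factors of $F^{J-j}\times\prod E_i$, which also suffices. The $A$-labels in a phase are uniform or point masses.

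By construction, a move runs the $\mu$-walk up to a randomized stopping time. Its tilted law is obtained by following the tilted moves of the preceding level.

Let $\delta_k$ be the supremum, over all starting states of level $k$, of the tilted expectation of
$$d(\nu)\,\mathbf 1\{\text{the outcome is nonterminal}\}.$$
If $\varepsilon_k\le1/2$, then after splitting, the probability of a nonterminal outcome with a nonuniform label is at most $2\delta_k$. In particular, across a corridor or screen,
$$\delta_{k+1}\le2\delta_k,\tag{4.2}$$
because a uniform first label makes the child's label uniform.

### Most labels are nearly uniform

**Lemma 5.** *For all large $R$ there is $\varepsilon_*>0$, independent of $S$ and $p$, such that $\delta_{k_0}\le e^{-m}$ whenever $\operatorname{Lip}f_j\le\varepsilon_*$ for all $j\le n$.*

*Proof.* Under the untilted law, the marked vertex performs a symmetric Markov chain on $O(R)$ states. It moves a bounded number of cells at each step. A function linear in the cell index, equal to $0$ and $1$ on the two zones, has Dirichlet energy $O(1/R)$. By the Dirichlet principle, the probability of reaching the other zone before returning to the starting zone is $O(1/R)$.

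From each point of a zone, a uniform factor is recorded within a bounded number of steps with probability bounded below, independently of $R$. For the $B$-zone this is the component split off above. For the $A$-zone we make the same splitting at $\alpha$, with $P^{(v)}_{A_{k_0}}$, and include it in the definition of the moves. Thus the expected number of visits to the zone before a uniform factor is bounded. The probability of reaching the other zone first is $O(1/R)$.

Fix $R$ large. For some $n_1$, with probability at least $1-e^{-m}/2$, a uniform factor occurs within $n_1$ steps and before the other zone is reached. We have $\mu f_j/f_j=\exp O(\varepsilon_*)$, since this holds for $f_0$ and is preserved by $\mu$. Hence, during the first $n_1$ steps or until termination, the tilted law has density $\exp O(n_1\varepsilon_*)$ with respect to the untilted law. Choose $\varepsilon_*$ small. ∎

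**Lemma 6.** *There is an absolute $\theta<1$ with the following property. Suppose $\varepsilon_k\le1/2$ throughout a phase and $\delta\le1/20$ at its top. Then, $j\ge1$ levels below its top,*
$$\delta\le C_E(J+N)\theta^j,$$
*where $C_E$ depends only on $\max|E_i|$.*

*Proof.* For a probability measure $\nu$ on a finite group $Z$, let $q(\nu)$ be its operator norm on the mean-zero functions in $\ell^2(Z)$. This is submultiplicative, and $d(\nu)\le|Z|q(\nu)$. Let $q_j$ be the supremum of the tilted expectation of $q(\nu_Z)\mathbf 1\{\text{nonterminal}\}$. The supremum is over starting states at level $j$ and over the displayed direct factors $Z$ of $A$ and $B$, and $\nu_Z$ is the marginal.

Given a uniform $A$-label, the marked point goes to any prescribed point with tilted probability at least $e^{-1/2}/120$.

At level $1$, an $A$-label is uniform if the first parent label is uniform. For a $B$-label, consider the event that the first three parent labels are uniform and the middle move sends the point to the other $B$-gate. This event, or termination, has probability at least an absolute $c>0$. On this event the components on $F^{J-1}$ are uniform, and the component on $E_i$ begins with $P_{D_i}P_{D_i'}$ or its reverse. That product has $q<1$, since $D_i$ and $D_i'$ generate $E_i$. Hence $q_1\le1-c_E$, with $c_E>0$ depending only on $\max|E_i|$.

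For $j\ge1$, a move at level $j+1$ begins with a parent $B$-move. With conditional probability at least $c(1-q_j)$, the following $A$-move terminates or leaves the point at the same gate. In the second case another parent $B$-label is multiplied in. Therefore
$$q_{j+1}\le q_j\big(1-c(1-q_j)^2\big).$$
After a number of levels depending only on $c_E$, we have $q_j\le1/2$. From then on $q_j$ decays at an absolute exponential rate. Finally, $d$ of a product measure is at most the sum of the values of $d$ on its factors. ∎

Let $\mathcal C_k$ be the cone of convergent nonnegative combinations of level-$k$ slices. Let $\mathcal C_k^D$ be the subcone generated by slices that are terminal or of type $D$. Then $\mathcal C_k=\mathcal C_k^A+\mathcal C_k^B$.

Let $\eta_1$ bound $\operatorname{Lip}$ on the terminal slices of levels $k_0,\dots,k_1$. Suppose $\varepsilon_k\le1/2$. Replacing a label $\nu$ in (4.1) by $P_D$ makes a relative error $O(d(\nu)\varepsilon_k)$, or $O(\eta_1)$ in a terminal term. So for every $\varphi\in\mathcal C_k^D$ there is $\varphi'$ in the other subcone with
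$$|\varphi-P_D\varphi'|\le C(\delta_k\varepsilon_k+\eta_1)\varphi.\tag{4.3}$$

## 5. The phases increase the gradient by a bounded factor

In this section all constants are absolute. Put $\mathcal A_k=P_A\mathcal C_k$. Taking suprema over nonzero $\varphi\in\mathcal C_k$, over all points, and over $\{D,D'\}=\{A,B\}$, define
$$t_k=\sup\Big|\frac{P_B\varphi}{P_A\varphi}-1\Big|,\qquad \lambda_k=\sup\Big|\frac{P_DP_{D'}P_D\varphi}{P_D\varphi}-1\Big|.$$
Both are $O(\varepsilon_k)$ when $\varepsilon_k\le1$. At the levels of a phase where $E\le B$, put
$$\zeta_k=\sup\{|\psi(gs)/\psi(g)-1|:\ 0\ne\psi\in\mathcal A_k,\ g\in G_k,\ s\in E\}.$$

Consider a block of a phase, from level $k$ to level $k+1$. For $x\in X=F$ put
$$U_x=P_{A'}^{(x)}P_{B'}^{(-x)},\qquad M_x=\tfrac12(U_x+U_{-x}).$$
Say that level $k$ *has error $\xi$* if both of the following hold.

* **(a)** Every $\varphi\in\mathcal C_k$ has $\psi_1,\psi_2\in\mathcal A_k$ with $|\varphi-P_B\psi_1-P_AP_B\psi_2|\le\xi\varphi$.
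* **(b)** Every $\psi\in\mathcal A_k$ satisfies $|P_B\psi-U_\alpha\psi|\le\xi\psi$.

Condition (b) is exact except in the first block of a phase. Three applications of (4.3) give (a) with
$$\xi=C(\delta_k\varepsilon_k+\eta_1).\tag{5.1}$$

**Lemma 7.** *There is an absolute $\varepsilon_0>0$ such that the following holds. Suppose level $k$ has error $\xi$, and $\varepsilon_k,\varepsilon_{k+1},\xi\le\varepsilon_0$. Then*
$$\lambda_k\le0.6\lambda_{k+1}+C\xi,\quad t_k\le t_{k+1}+C(\lambda_{k+1}+\xi),\quad \varepsilon_k\le C(t_{k+1}+\lambda_{k+1}+\xi).\tag{5.2}$$
*Condition (a) holds at level $k+1$ with error $C\xi$. If the block is not the first of its phase, then also $\zeta_k\le0.6\zeta_{k+1}+C\xi$.*

*Proof.* Write $\approx$ for pointwise equality up to relative error $O(\xi)$. By (b) and $A$-invariance,
$$P_B\psi\approx U_\alpha\psi,\qquad P_AP_B\psi\approx\operatorname*{avg}_yM_y\psi\qquad(\psi\in\mathcal A_k).\tag{5.3}$$
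Applying $P_A$ to (a) shows that every $\psi\in\mathcal A_k$ satisfies $\psi\approx\operatorname{avg}_yM_y\psi'$ for some $\psi'\in\mathcal A_k$.

Fix $x$. Let $\mathcal A^x$ be the cone of convergent nonnegative combinations of functions $M_{y_1}\cdots M_{y_r}\psi$, with $\psi\in\mathcal A_k$, $r\ge0$ and all $y_j\ne\pm x$. As functions of coordinate $x$, or of coordinate $-x$, its members belong to $\mathcal C_{k+1}$.

The operators $M_y$ commute, and each changes a member of $\mathcal A_k$ by a factor $1+O(\varepsilon_0)$. So every $\chi\in\mathcal A^x$ satisfies $\chi\approx M_x\chi_1+\chi_2$, with $\chi_1,\chi_2\in\mathcal A^x$ and $\chi_2\le(1-c)\chi$. Iterate on $\chi_2$ and sum the geometric series of errors. This gives
$$\chi\approx M_x\chi'\quad\text{for some }\chi'\in\mathcal A^x.\tag{5.4}$$

For $\psi\in\mathcal A_k$, apply (5.4) twice to write $\psi\approx M_x^2\chi$. Since $U_{\pm x}$ are idempotent,
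$$(M_x-1)M_x^2=\tfrac18\big[(U_xU_{-x}U_x-U_x)+(U_{-x}U_xU_{-x}-U_{-x})\big].$$
On $\chi$, the right side has absolute value at most $\frac14((1+\lambda_{k+1})^2-1)M_x\chi$. For small $\varepsilon_0$ it follows that
$$|M_x\psi-\psi|\le\lambda\psi,\qquad |P_AP_B\psi-\psi|\le\lambda\psi,\qquad\text{where }\lambda=0.55\lambda_{k+1}+C\xi.\tag{5.5}$$

Now take $\varphi,\psi_1,\psi_2$ as in (a). Applying the positive operators $P_B$, $P_AP_B$ and $P_BP_AP_B$ to (5.5) gives $\lambda_k\le\lambda+C\xi$.

Put $\psi=\psi_1+\psi_2$. Up to relative errors $O(\lambda)$, we have $P_B\varphi=U_\alpha\psi$ and $P_A\varphi=M_\alpha\psi$. With $t=t_{k+1}$, comparison with $P_{A'}^{(\alpha)}P_{A'}^{(\beta)}\psi$ gives
$$\frac{1-t}{1+t}\le\frac{U_\beta\psi}{U_\alpha\psi}\le\frac{1+t}{1-t},\qquad\text{so}\qquad 1-t\le\frac{U_\alpha\psi}{M_\alpha\psi}\le1+t.$$
This proves the bound on $t_k$. It also shows that $\varphi$ is within relative error $O(t+\lambda)$ of both $\psi$ and $P_B\psi$. These are respectively $A$-invariant and $B$-invariant, which bounds $\varepsilon_k$.

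To obtain (a) at the next level, fix $x$ and start from $\varphi\approx U_\alpha\psi_1+\operatorname{avg}_yU_y\psi_2$. Substitute (5.4) repeatedly, splitting $M_x$ into its two terms each time. Stop expanding a term as soon as its operator in coordinate $x$ ends in $P_{B'}P_{A'}$. That operator is then $P_{B'}P_{A'}$ or $P_{A'}P_{B'}P_{A'}$. In every two substitutions a fixed fraction of the remaining function stops, so the errors total $O(\xi)$. Restricting to coordinate $x$ gives (a).

Finally, for the bound on $\zeta_k$, write $\psi\approx\frac12U_\alpha\chi+\frac12U_\beta\chi$. The group $E$ acts in coordinate $\beta$, so the first term is $E$-invariant. The second is a fraction $\frac12+O(\varepsilon_0)$ of the total, and as a function of coordinate $\beta$ it belongs to $\mathcal A_{k+1}$. ∎

**Proposition 8.** *Suppose the stage is admissible and $\delta_{k_0}\le e^{-m}$. Put $\varepsilon=\max_{k_0\le k\le k_1}\varepsilon_k$. If $\varepsilon\le\varepsilon_0$ and $\eta_1$ is sufficiently small in terms of $K$, then*
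$$\varepsilon\le C\varepsilon_{k_1}+C^K\eta_1.$$

*Proof.* Number the levels of a phase $0,\dots,J$. Lemma 6 and (3.2), applied phase by phase, give
$$\delta_0\le e^{-cJ},\qquad \delta_j\le e^{\sqrt J}\theta^j.\tag{5.6}$$
We claim that every block of this phase has error at most
$$e^{-cJ}\varepsilon+C^J\eta_1.\tag{5.7}$$
Call a quantity *negligible* if it has a bound of this form.

By (5.1) and (5.6), the errors at levels $j\ge J/2$ are negligible. The recursion for $\zeta$, started from $\zeta_J\le C\varepsilon$, shows that $\zeta_{\lceil J/2\rceil}$ is negligible. By (4.3), every function in the cone at that level is, up to negligible error, of the form $P_A\varphi_1+P_B\varphi_2$. Its relative variation under $E$ is therefore negligible.

The same holds at all levels $1\le j\le J/2$. Indeed, $s\in E$ acts there as $s^{(\beta)}$, so its variation at level $j$ is bounded by its variation at level $j+1$.

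The bound at level $1$ gives (b) at level $0$, with negligible error: the averages over $\prod D_i$, $\prod D_i'$ and $E$ can all be omitted at negligible cost. Condition (a) at level $0$ follows from (5.1). Lemma 7 now propagates this error downwards, losing a factor $C$ at each level. For a sufficiently small absolute $c_1>0$, the error remains negligible for $j\le c_1J$. For $j>c_1J$ use (5.1) and (5.6) again. This proves (5.7).

Summing the recursions (5.2) gives
$$\varepsilon\le C\varepsilon_{k_1}+C\Big(\sum_rJ_re^{-cJ_r}\Big)\varepsilon+C^K\eta_1.$$
By (3.2), the coefficient of $\varepsilon$ on the right is at most $1/2$ if $m$ is large. ∎

## 6. Positive harmonic functions grow subexponentially

Put $\|g\|=\sup_u|\log(u(g)/u(1))|$, where $u$ ranges over the positive $\mu$-harmonic functions on $G$. This is subadditive, and $\|g\|\le C|g|$. In this section constants may depend on the prefix, $i$, $R$ and $S$, but not on $p$.

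**Lemma 9.** *For every $\kappa>0$ there is $C_\kappa$ such that, for admissible stages, all $v\in V_{k_1}$ and all $g\in\Lambda$,*
$$\|g^{(v)}\|\le\kappa|g|+C_\kappa^K(1+|g|)^a.\tag{6.1}$$
*In particular, $\|g\|=o(|g|)$ on $G$.*

*Proof.* Let $k$ be the top level of the $j$th copy of $\Sigma_0$ after level $k_1$. We first prove
$$\|h^{(w)}\|\le C_0|h|+C_j^K(1+|h|)^a\qquad(h\in G_k,\ w\in V_k),\tag{6.2}$$
with $C_0$ depending only on $m$.

Use the untilted moves, with a sufficiently long horizon. Lemmas 5 and 6 and (4.2) show that $\delta_k$ is smaller than any prescribed absolute constant if $m$ is large.

Let $l=|h|\ge1$. Wait until the slice at $w$ has a type, make $4l$ moves, and group them into $2l$ pairs. Call a pair *bad* if it has a nonterminal move with a nonuniform label. Conditionally on the past, this has probability at most $4\delta_k$. With probability at least
$$1-\sum_{r\ge1}2^r(4\delta_k)^{r/6}\ge\tfrac34,$$
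at most one sixth of the pairs in every final segment are bad.

A move at any level takes a bounded expected number of moves of the preceding level. This follows from transitivity and the lower bound on the probability of uniform labels. In a phase only the $A$-labels matter for this. Hence, with probability at least $3/4$, our procedure uses at most $T=C_j^Kl$ steps of $\mu$. Take the horizon larger than $T$.

On the intersection of these two events, the convolution of the labels gives mass at least $|B_k|^{-4l}$ to every element of length at most $l$. Indeed, in a good pair we can choose letters that reduce the distance to a given target by one, or keep it at zero. A bad pair increases that distance by at most two. The condition on final segments makes the final distance zero.

Write the stopped position of the walk as $z^{(w)}y$, with $y_w=1$. We obtain a measure $\varrho$ of mass at least $1/2$ on the possible $y$ such that
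$$\sum_{r\le T}\mu^r(z^{(w)}y)\ge|B_k|^{-4l}\varrho(y)\qquad(|z|\le l).\tag{6.3}$$
Taking $z=1$ shows that $\varrho$ is supported in a ball of radius $CT$. Sections of letters are letters, so (3.4) bounds the size of this ball by $\exp(C^KT^a)$. Choose $y$ with $\varrho(y)\ge\frac12\exp(-C^KT^a)$.

Symmetry of $\mu$ gives $\|x\|\le-\log\mu^r(x)$ for every $r$. Apply (6.3) with $z=1$ and $z=h$, and use $\|h^{(w)}\|\le\|h^{(w)}y\|+\|y\|$. This proves (6.2).

Now write $g\in\Lambda$ as the product of its sections at level $k$ and a permutation from a fixed finite group. By (3.3), these sections have total length at most $2(2/3)^j|g|+C_j$. Their number does not depend on $p$. The copy of the permutation at $v$ has length at most $C_j^K$ in $G$. Summing (6.2), with $j$ large in terms of $\kappa$, gives (6.1). Applying (6.1) to the finitely many level-$k_1$ sections of an element of $G$ gives the last assertion. ∎

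## 7. From approximate heat flow to harmonicity

Equation (4.3) says that slices approximately solve a heat equation. The next lemma shows that they are approximately harmonic, even though (6.1) is useful only at a very large scale.

**Lemma 10.** *Let $(\Lambda;A,B)$ be amenable, and put $L=P_AP_BP_A$. Consider a sequence of families $\mathcal S$ of positive right $A$-invariant functions with $\operatorname{Lip}\le1$, and positive numbers $\delta\to0$. Assume:*

1. *Every $\psi\in\mathcal S$ has some $\psi'\in\mathcal S$ with $e^{-\delta}\le L\psi'/\psi\le e^\delta$.*
2. *For each $\kappa>0$ there are integers $N$ with $N\sqrt\delta\to0$ such that, eventually, $L^{2^N}\psi\le e^{\kappa2^N}\psi$ for all $\psi\in\mathcal S$.*

*Then every pointwise limit of normalized translates of members of these families satisfies $L\psi=\psi$.*

*Proof.* Constants here depend on $|B|$. We first show, for small $\delta$, that
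$$(L^n\psi)^2\le e^{Cn\sqrt\delta}\,\psi\,L^{2n}\psi\qquad(\psi\in\mathcal S,\ n\ge1).\tag{7.1}$$

Put $\psi_0=\psi$ and $\psi_{r+1}=\psi_r'$, and let $j=\lceil n/\sqrt\delta\rceil$. On $A$-invariant functions, $L=b+L'$, where $b=1/|B|$ and $L'$ preserves positivity. At a fixed point write
$$a_r=L^r\psi_j=\sum_l\binom rl b^{r-l}L'^{\,l}\psi_j.$$
Then $a_{j+r}$ is within a factor $e^{\delta j}$ of $L^r\psi$.

The Lipschitz bound gives $(L-b/2)\psi_r\le(1-c)L\psi_r$. Therefore
$$(L-b/2)^{j+n}\psi_j\le e^{-cj/2}a_{j+n}.$$
The left side is the sum defining $a_{j+n}$, with its $l$th term multiplied by $2^{-(j+n-l)}$. So the terms with $j+n-l\le cj/4$ contribute at most $e^{-cj/4}a_{j+n}$.

For the remaining terms, $j-l\ge cj/8$. On $r\ge j$, the second derivative of $\log\binom rl$ is at least $-1/(j-l)$. Hence
$$\binom{j+n}l^2\le e^{Cn^2/j}\binom jl\binom{j+2n}l.$$
Cauchy–Schwarz gives $(1-e^{-cj/4})^2a_{j+n}^2\le e^{Cn^2/j}a_ja_{j+2n}$, which implies (7.1).

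Let $\mathcal R(n)$ be the supremum of $\log(L^n\psi/\psi)$ over $\mathcal S$ and over all points. By (7.1), $2\mathcal R(n)\le\mathcal R(2n)+Cn\sqrt\delta$. Iterating,
$$\mathcal R(1)\le2^{-N}\mathcal R(2^N)+CN\sqrt\delta\le\kappa+o(1).$$
Thus $\limsup\mathcal R(1)\le0$.

Pass to a subsequential limit of the whole sequence $(\psi_r)$. In the limit, $\psi_r=L\psi_{r+1}\le\psi_{r+1}$. By (7.1), the sequence $r\mapsto\psi_r(g)$ is log-convex. Kesten's theorem gives $\psi_r(g)\le\psi_0(g)/L^r(1)=e^{o(r)}$, where $L^r(1)$ is the return probability. A nondecreasing log-convex sequence of subexponential growth is constant. Hence $L\psi_0=\psi_0$. ∎

## 8. Proof of Proposition 4

Fix $R$ as in Lemma 5. We will choose $S$, then $p$, and finally an auxiliary number $\eta>0$.

Let $u$ be a minimal positive $\mu$-harmonic function, and define
$$f_0(x)=\sup_yu(xy)e^{-\eta|y|},\qquad f_j=\mu^jf_0.$$
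Then $\operatorname{Lip}f_0\le\eta$, and Lemma 9 gives $u\le f_0\le C_\eta u$. Consequently, for all $j$,
$$u\le f_j\le C_\eta u,\qquad e^{-C\eta}\le\mu f_j/f_j\le e^{C\eta}.\tag{8.1}$$
For fixed $p$, we have $\eta_1\to0$ as $\eta\to0$.

Let $\bar\varepsilon(n)$ be the supremum of $\operatorname{Lip}$ over the $f_j$ with $j\le n$ and over their slices of levels $k_0,\dots,k_1$. The constants $C_1,C_2,\varepsilon_*$ below depend only on the prefix, $i$ and $R$.

**Step 1: a bound for one time step.** We have
$$\bar\varepsilon(n)\le C_1\bar\varepsilon(n-1).\tag{8.2}$$
For $f_n$ this follows from the bounded support of $\mu$. A slice of $f_n$ is an average of functions $h\mapsto\varphi(hs)$, where $s$ is a letter and $\varphi$ is a slice of $f_{n-1}$. Such a function has $\operatorname{Lip}\le3\operatorname{Lip}\varphi$.

**Step 2: reduction to the screen.** Decrease $\varepsilon_*$ if necessary, and suppose that $\bar\varepsilon(n)\le\varepsilon_*$. We claim that
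$$\bar\varepsilon(n)\le C_2\varepsilon_{k_1}+o(1)\qquad(\eta\to0,\ p\text{ fixed}),\tag{8.3}$$
uniformly in $n$ and $u$. For the slices this is Lemma 5 and Proposition 8.

For $f_j$ itself, write $G=G_{k_0}\wr Q$ with $Q$ finite, and consider the function $q\mapsto f_j(xq)$ on $Q$. By (8.1), it is harmonic for the image of $\mu$, up to relative error $O(\varepsilon_{k_0}+\eta)$. That walk on $Q$ is irreducible, so the function is constant up to a relative error of the same order. The sections of a letter at level $k_0$ are letters. It follows that $\operatorname{Lip}f_j=O(\varepsilon_{k_0}+\eta)$.

**Step 3: the bound at the screen.** Fix $S$. For each $p$, take $\eta$ sufficiently small. We claim that, whenever $\bar\varepsilon(n)\le\varepsilon_*$,
$$\varepsilon_{k_1}\le\log\rho(\Lambda)+o(1)\qquad(p\to\infty),\tag{8.4}$$
uniformly in $n$, $u$ and $\mu$.

Apply Lemma 10 to $\mathcal S=P_A\mathcal C^A_{k_1}\setminus\{0\}$, along an arbitrary sequence of such data. The last phase has length at least $c_SK$. Thus (5.6) and (4.3) give hypothesis 1 with $\delta=e^{-c_S'K}$, provided $\eta$ is small enough.

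By (8.1), as $\eta\to0$ the normalized translates of the $f_j$ are precompact, and all their limits are harmonic. So for $\eta$ small in terms of $p$ and $\mu$,
$$f_j(xg^{(v)})\le2e^{\|g^{(v)}\|}f_j(x)$$
for all $j$ and $x$, all $v\in V_{k_1}$, and all $g\in\Lambda$ with $|g|\le2^{K^2}$. Since $a<1$, Lemma 9 now gives hypothesis 2 with $N=\lceil C_\kappa'K\rceil$. Here $N\sqrt\delta\to0$.

Each limit $\psi$ therefore gives a harmonic pair $(\psi,P_B\psi)$. By (4.3), every typed slice is asymptotic to a member of $\mathcal S$ or of $P_B\mathcal S$. The other slices are convex combinations of typed and terminal ones. Now (2.1) and compactness give (8.4).

**Step 4: induction on time.** Put $\varepsilon'=\min(\varepsilon_*/C_1,1/i)$. By (3.1), choose $S$ with $C_2\log\rho(\Lambda)\le\varepsilon'/2$. Then choose $p$ large and $\eta$ small, so that $\bar\varepsilon(0)\le\varepsilon'$ and, by (8.3) and (8.4),
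$$\bar\varepsilon(n)\le\varepsilon_*\quad\Longrightarrow\quad\bar\varepsilon(n)\le\varepsilon'.$$
Together with (8.2), this gives $\bar\varepsilon(n)\le\varepsilon'$ for every $n$.

A subsequential limit of the Cesàro averages of the $f_j$ is harmonic and has $\operatorname{Lip}\le\varepsilon'$. By (8.1) it lies between $u$ and $C_\eta u$. Minimality makes it a positive multiple of $u$. Hence $\operatorname{Lip}u\le1/i$ for every minimal positive harmonic function, and therefore for every positive harmonic function. This proves Proposition 4 and the Theorem. ∎

## References

Question numbers refer to the arXiv versions.

[AK] G. Amir and G. Kozma, *Every exponential group supports a positive harmonic function*, arXiv:1711.00050.

[BE] P. Bougerol and L. Élie, *Existence of positive harmonic functions on groups and on covering manifolds*, Ann. Inst. H. Poincaré Probab. Statist. 31 (1995).

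[Br] J. Brieussel, *Amenability and non-uniform growth of some directed automorphism groups of a rooted tree*, Math. Z. 263 (2009).

[BV] L. Bartholdi and B. Virág, *Amenability via random walks*, Duke Math. J. 130 (2005).

[CD] G. Choquet and J. Deny, *Sur l'équation de convolution $\mu=\mu*\sigma$*, C. R. Acad. Sci. Paris 250 (1960).

[FHTV] J. Frisch, Y. Hartman, O. Tamuz and P. Vahidi Ferdowsi, *Choquet–Deny groups and the infinite conjugacy class property*, Ann. of Math. 190 (2019).

[Gr] R. Grigorchuk, *Degrees of growth of finitely generated groups and the theory of invariant means*, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984).

[HS] W. Hebisch and L. Saloff-Coste, *Gaussian estimates for Markov chains and random walks on groups*, Ann. Probab. 21 (1993).

[Ke] H. Kesten, *Full Banach mean values on countable groups*, Math. Scand. 7 (1959).

[Ma] G. Margulis, *Positive harmonic functions on nilpotent groups*, Soviet Math. Dokl. 7 (1966).

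[MST] M. Mukherjee, S. Samanta and S. Thandar, *Green geometry, Martin boundary and random walk asymptotics on groups*, arXiv:2405.07688.

[Po] P. Polymerakis, *Positive harmonic functions on groups and covering spaces*, arXiv:1906.11723.

[PY] I. Perl and A. Yadin, *Polynomially growing harmonic functions on connected groups*, Groups Geom. Dyn. 17 (2023); arXiv:1906.04971.

[Se] D. Segal, *The finite images of finitely generated groups*, Proc. London Math. Soc. 82 (2001).

[To] M. Tointon, *Characterisations of algebraic properties of groups in terms of harmonic functions*, Groups Geom. Dyn. 10 (2016); arXiv:1409.6326.
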